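\documentclass{amsart}
\usepackage{a4wide,amssymb,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}

\title{Weak mixing for Pascal adic transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We investigate the eigenvalues of sequences of morphisms whose Bratteli diagram is the Pascal graph, which is the basic example with alphabets of unbounded size.
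We prove that the Pascal adic transformation is weakly mixing for each of its non-atomic ergodic measures, which answers a question of Vershik.
The same holds for the Vershik map of every order on the Pascal graph.
More generally, we show that a circle-valued function of the first $j$ edges is a measurable coboundary if and only if its sum over each tower of level~$j$ vanishes.
The proofs rest on a Diophantine result: a real linear combination of neighbouring binomial coefficients cannot stay close to the integers along a random path of Pascal's triangle, unless it is an integer combination.
As an application, we determine the eigenvalues of the associated special flows and induced maps, and we decide when the associated compact abelian extensions are weakly mixing.
\end{abstract}

\maketitle

\section{Introduction}
Given a sequence of morphisms $\sigma_n:\,\A_{n+1}\to\A_n^+$, the eigenvalues of the dynamical system that it generates are governed by the lengths of the iterated images of letters.
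The link is made by \emph{recognizability}, which turns these images into Kakutani-Rohlin towers.
For primitive substitutions, Host \cite{Host} used the towers to describe the eigenvalues and to show that measurable eigenfunctions are continuous.
Berth\'e, Steiner, Thuswaldner and Yassawi \cite{BSTY} made the towers available for a large class of non-stationary sequences.
They proved eventual recognizability for aperiodic points when the alphabets are bounded, under mild conditions that were later removed in \cite{BPRS}.
They also showed that a recognizable, everywhere growing sequence generates a shift which is almost conjugate to its natural Bratteli-Vershik system.
Measurable eigenvalues of such systems are studied in \cite{CDHM,BDM05,BDM10} in the linearly recurrent and finite rank cases; see \cite{BCE} for recent work on continuous eigenvalues.

Much less is known when the alphabets grow, and the eigenvalue problem has remained open for the simplest example.
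Here $\A_n$ consists of the pairs $(a,b)$ of non-negative integers with $a+b=n$, and
\[
\sigma_n:\ (a,b)\mapsto (a-1,b)\,(a,b-1),
\]
where a letter with a negative coordinate is omitted.
The Bratteli diagram is Pascal's triangle, the lengths are the binomial coefficients, and the Vershik map is the \emph{Pascal adic transformation}.
Its non-atomic ergodic measures are the Bernoulli measures~$\mu_p$, $0<p<1$.
This transformation appears in work of Hajian, Ito and Kakutani \cite{HIK}.
Vershik \cite{Ver85} introduced it as an adic transformation, and the question of whether it is weakly mixing goes back to him.

Petersen and Schmidt \cite{PS} proved that it is totally ergodic.
They observed that, if $e^{2\pi i\alpha}$ is an eigenvalue, then $\alpha\binom{n}{k_n}$ tends to~$0$ modulo one along almost every path $(n,k_n)$.
Adams and Petersen \cite{AP} studied these sequences for generic~$\alpha$.
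Janvresse and de la Rue \cite{JR} showed that the transformation is loosely Bernoulli.
M\'ela and Petersen \cite{MP} proved that its coding by the first edge is essentially faithful, which is the form that recognizability takes here, and that the resulting shift is \emph{topologically} weakly mixing.
Frick, Petersen and Shields \cite{FPS} obtained such results for every order on the diagram, with a coding by three edges.
An argument for weak mixing, along lines different from ours, was sketched in \cite{Ver11}; to our knowledge it has not been completed.

We have three main results.
The first is Theorem~\ref{t:wm}, which states that the Pascal adic transformation is weakly mixing for each~$\mu_p$.
In fact, this property does not depend on the order: one may exchange the two letters of $\sigma_n(a,b)$ for an arbitrary set of vertices $(a,b)$, and the resulting Vershik map is still weakly mixing.

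The second result, Theorem~\ref{t:cob}, contains the first and plays the role of Host's theorem in this setting.
For every order, if a function of the first $j$ edges with values in $\R/\Z$ is a measurable coboundary, then its sum over each tower of level~$j$ vanishes, and the transfer function is again a function of the first $j$ edges.

Both follow from our third result, Theorem~\ref{t:dio}.
Its simplest case gives a constant $\eta>0$, depending only on~$p$, with the following property.
For every real $\alpha\notin\Z$, along $\mu_p$-almost every path, the distance from $\alpha\binom{n}{k_n}$ to the integers exceeds~$\eta$ infinitely often.
The general case concerns real linear combinations of neighbouring binomial coefficients.
It is needed even for eigenvalues as soon as the order is arbitrary.

Let us describe the difficulty and how we overcome it.
If the numbers $\alpha\binom{a+b}{a}$ are close to integers on a large square, then the errors satisfy Pascal's rule.
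One would like to conclude that they grow exponentially, but Pascal's rule has bounded solutions, such as $\cos(\pi(a-b)/3)$.
We therefore also use the relation $(b+1)\binom{a+b+1}{a}=(a+1)\binom{a+b+1}{a+1}$.
Its failure for the nearest integers is an integer solution of Pascal's rule of polynomial size.
A Fourier estimate shows that this solution is a quasi-polynomial, and congruences modulo many primes then force it to vanish.
Thus the nearest integers are exactly proportional to the binomial coefficients on a smaller square.
Finally, we show that the boundary of the region where this holds contains so many large errors that a random path cannot avoid them.

Two ingredients are inspired by earlier work.
The martingale in Section~\ref{sec:cob} is the usual one in the study of eigenvalues of adic systems; see \cite{CDHM,BDM05}.
Lemma~\ref{l:fourier} is a finite version of the idea, used by Lind, Schmidt and Verbitskiy \cite{LSV} for algebraic $\Z^d$-actions, of multiplying by a polynomial that vanishes on the unitary zeros of a recurrence.
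Apart from textbook results in probability, ergodic theory and elementary number theory, the proofs are self-contained.

The paper is laid out as follows.
Section~\ref{sec:def} contains the definitions and basic facts on solutions of Pascal's rule.
We prove the Diophantine result in Section~\ref{sec:dio}, and the results on coboundaries and weak mixing in Section~\ref{sec:cob}.
Section~\ref{sec:cons} gives consequences for $S$-adic shifts, flows and extensions.

\section{The Pascal diagram}\label{sec:def}

\subsection{Orders, morphisms and Vershik maps}\label{sec:orders}
Let $\N=\{0,1,2,\dots\}$ and $\T=\R/\Z$, and let $\|\cdot\|$ denote the distance to the nearest integer.
For $z=(a,b)\in\Z^2$, set $|z|=|a|+|b|$.
We order $\Z^2$ coordinatewise.
Rectangles, rows ($b$ constant) and columns ($a$ constant) are sets of lattice points.

The vertices of level~$n$ of the \emph{Pascal diagram} form the set $\A_n=\{z\in\N^2:\,|z|=n\}$.
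The \emph{parents} of $(a,b)$ are those of the points $(a-1,b)$, $(a,b-1)$ that lie in~$\N^2$.
A word with $a$ zeros and $b$ ones is a \emph{path} from $(0,0)$ to $(a,b)$.
The number of these paths is
\[
C(a,b)=\frac{(a+b)!}{a!\,b!},
\]
and we set $C(z)=0$ for $z\notin\N^2$.
Let $X=\{0,1\}^\N$ be the space of infinite paths, and let $Z_n(x)\in\A_n$ be the endpoint of~$x_{[0,n)}$.
Throughout, we fix $0<p<1$, put $q=1-p$, and let $\mu_p$ be the product measure on~$X$ for which the letter~$0$ has probability~$p$.
Then $(Z_n)$ is a random walk with steps $(1,0)$ and $(0,1)$.

\begin{definition}[Orders and towers]
An \emph{order}~$\omega$ designates, for each vertex~$w$ with two parents, a first parent~$w'$ and a second parent~$w''$.
The \emph{tower} of a vertex is the list of the paths to it, ordered recursively.
The tower of~$w$ consists of the tower of~$w'$ followed by the tower of~$w''$, each path being extended by the edge to~$w$.
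The \emph{Vershik map} $T_\omega$ replaces a prefix of $x\in X$ that is not last in its tower by the next path in that tower.
\end{definition}

The point $T_\omega(x)$ does not depend on the choice of the prefix.
The order in which $w'=(a-1,b)$ for all $w=(a,b)$ gives the Pascal adic transformation $0^i1^k10x\mapsto1^k0^i01x$.
An order is the same thing as a sequence of morphisms with the Pascal incidence matrices: put $\sigma_n(w)=w'w''$, and let $\sigma_n(w)$ be the parent of~$w$ when there is only one.

The probability that $x_{[0,n)}$ is last (or first) in its tower is the expectation of $1/C(Z_n)$, which tends to~$0$.
Hence $T_\omega$ is defined and invertible $\mu_p$-almost everywhere, and it preserves~$\mu_p$.
Up to a null set, its orbits are the orbits of the group of finite permutations of the coordinates.
By the theorems of Hewitt-Savage and de Finetti, the measures $\mu_p$ are ergodic, and they are the only non-atomic ergodic invariant probability measures.

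\begin{definition}[Local functions and tower sums]
A function $\varphi$ on~$X$ with values in an abelian group is \emph{$j$-local} if $\varphi(x)$ depends only on $x_{[0,j)}$.
For $z\in\N^2$ with $|z|\ge j$, its \emph{tower sum} $\varphi[z]$ is the sum of $\varphi(\gamma)$ over the paths~$\gamma$ to~$z$.
\end{definition}

Tower sums do not depend on the order, and they satisfy
\begin{equation}\label{e:sums}
\varphi[z]=\sum_{v\in\A_j}C(z-v)\,\varphi[v].
\end{equation}

\subsection{Pascal arrays and linear forms}
A function $F$ on a rectangle~$Q$, or on~$\Z^2$, is a \emph{Pascal array} if
\[
F(a,b)=F(a-1,b)+F(a,b-1)
\]
whenever the three points lie in its domain.
We regard such arrays as linear forms on the ring $\cR=\Z[t,t^{-1},(1-t)^{-1}]$.
Put
\[
e_{a,b}=t^{-a-1}(1-t)^{-b-1},\qquad \Phi=1-t(1-t).
\]
Then $e_{a-1,b}=t\,e_{a,b}$ and $e_{a,b-1}=(1-t)\,e_{a,b}$.
So each linear form $F$ on~$\cR$ defines a Pascal array $F(z)=F(e_z)$.
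The diagonal difference $\Delta F(a,b)=F(a,b)-F(a-1,b-1)$ is then $F(\Phi e_{a,b})$.
The roots of~$\Phi$ are the primitive sixth roots of unity~$\zeta_\pm$.

\begin{lemma}\label{l:forms}
Let $Q=[a_0,a_1]\times[b_0,b_1]$ and $d=a_1-a_0+b_1-b_0$.
The group $V_Q$ generated by the $e_z$, $z\in Q$, consists of the products of $e_{a_1,b_1}$ with the integer polynomials of degree at most~$d$.
Each real Pascal array on~$Q$ is given by a unique linear form on~$V_Q$, which is integer-valued if the array is.
\end{lemma}

\begin{proof}
For $z$ in the last column or in the bottom row of~$Q$, the quotients $e_z/e_{a_1,b_1}$ are integer polynomials of degrees $0,1,\dots,d$ with leading coefficients~$\pm1$.
So these $e_z$ form a basis of~$V_Q$.
A Pascal array on~$Q$ is determined by its values on this column and this row.
\end{proof}

Thus $V_Q\otimes\Q$ is the space of rational functions whose only poles are $0$ and~$1$, of orders at most $a_1+1$ and $b_1+1$, and which vanish at infinity to order at least $a_0+b_0+2$.
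Leibniz' rule gives the derivatives
\begin{equation}\label{e:der}
e_{a,b}^{(k)}=\sum_{r=0}^k(-1)^r\binom kr\,(a+1)\cdots(a+r)\,(b+1)\cdots(b+k-r)\;e_{a+r,\,b+k-r}.
\end{equation}

For $D\in\R[t]$, define the linear form
\[
G_D(e)=\operatorname{Res}_{t=0}(De).
\]
Then $\Delta G_D=G_{\Phi D}$.
If $\deg D\le j$, then integration by parts gives
\begin{equation}\label{e:ode}
G_D(e^{(j+1)})=0\qquad\text{for all } e\in\cR.
\end{equation}
In this case we can write $D=\sum_{v\in\A_j}\beta_v\,t^{v_1}(1-t)^{v_2}$, and $D\in\Z[t]$ if and only if all $\beta_v$ are integers.
Since $\operatorname{Res}_{t=0}e_z=C(z)$ whenever the sum of the coordinates of $z$ is non-negative, we have
\begin{equation}\label{e:GD}
G_D(z)=\sum_{v\in\A_j}\beta_v\,C(z-v)\qquad(z\in\N^2,\ |z|\ge j).
\end{equation}
By \eqref{e:sums}, the arrays $G_D$ with $\deg D\le j$ are therefore the tower sums of the real $j$-local functions.

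Next we show that a bounded Pascal array varies slowly along diagonals.

\begin{lemma}\label{l:fourier}
For each $J\ge1$, there is a constant $B_J$ such that, for all $r\ge2J$ and every real Pascal array $F$ on a square $y+[-r,r]^2$, we have
\[
|\Delta^JF(y)|\le B_J\,r^{1-J/2}\max|F|.
\]
\end{lemma}

\begin{proof}
Let $\xi_1F(a,b)=F(a-1,b)$ and $\xi_2F(a,b)=F(a,b-1)$, and set
\[
f=1-\xi_1-\xi_2,\qquad f^*=1-\xi_1^{-1}-\xi_2^{-1},\qquad H=1-ff^*/9,\qquad s=r-J.
\]
Pascal's rule is $fF=0$.
The Laurent polynomial $\Delta^J(1-H^s)$ is the product of $f$ with a Laurent polynomial whose exponents lie in $[-s,r-1]^2$.
Hence $\Delta^JF(y)=\Delta^JH^sF(y)$.

Now evaluate these polynomials on the torus $|\xi_1|=|\xi_2|=1$.
There $f^*=\bar f$ and $|f|\le3$, so $0\le H\le\exp(-|f|^2/9)$.
The identity $\Delta=1-\xi_1\xi_2=f-\xi_1\xi_2f^*$ gives $|\Delta|\le2|f|$.
Thus $|\Delta^JH^s|=O(s^{-J/2})$ on the torus.
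The polynomial $\Delta^JH^s$ has its exponents in $[-r,r]^2$.
By the Cauchy-Schwarz inequality and Parseval's identity, the sum of the absolute values of its coefficients is $O(r\,s^{-J/2})$.
\end{proof}

\section{Binomial coefficients modulo one}\label{sec:dio}

\subsection{Statement of the result}

\begin{theorem}\label{t:dio}
For each $0<p<1$ and $j\ge0$, there is $\eta>0$ with the following property.
If $D\in\R[t]$ has degree at most~$j$ and $D\notin\Z[t]$, then $\mu_p$-almost surely
\[
\|G_D(Z_n)\|>\eta\qquad\text{for infinitely many } n.
\]
\end{theorem}

For $j=0$, we have $G_\alpha(Z_n)=\alpha\,C(Z_n)$.
Throughout this section, all polynomials called $D$ or $D_0$ have degree at most~$j$.
The constants $c,K,K_0,K_1,\dots$ are positive and depend only on $j$ and~$p$; the values of $c$ and $K$ may change from line to line.

\subsection{Growth of the arrays $G_D$}
Let $u^{\underline k}=u(u-1)\cdots(u-k+1)$.
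By \eqref{e:GD}, for $z=(a,b)\in\N^2$ with $|z|\ge j$, we have
\[
G_D(z)=W(z)\,E_D(z),\qquad W(z)=\frac{(a+b-j)!}{a!\,b!},\qquad E_D(z)=\sum_{v\in\A_j}\beta_v\,a^{\underline{v_1}}\,b^{\underline{v_2}}.
\]
The polynomial $E_D$ has total degree at most~$j$, and it is non-zero if $D\ne0$.

Put $\lambda=1+\min(p,q)/4$ and $\Theta=3/\min(p,q)$, and consider the truncated cone
\[
\cK=\{z=(a,b)\in\N^2:\ a\ge p|z|/2,\ b\ge q|z|/2,\ |z|\ge n_*\}.
\]
We have $W(a+1,b)/W(a,b)=(a+b-j+1)/(a+1)$, and similarly for~$b$.
We can therefore choose $n_*$ so large that
\begin{equation}\label{e:ratio}
\lambda\le\frac{W(a+1,b)}{W(a,b)}\le\Theta,\qquad \lambda\le\frac{W(a,b+1)}{W(a,b)}\le\Theta\qquad\text{on } \cK+[0,j]^2.
\end{equation}
As $G_D$ may have zeros, we measure its size by
\[
M_D(z)=\max\{|G_D(u)|:\,u\in z+[0,j]^2\}.
\]

\begin{lemma}\label{l:growth}
There is a constant $K_0$ such that, for all $D$ and all $z,z'\in\cK$,
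\[
M_D(z')\le K_0\,(1+|z'-z|)^j\,\frac{W(z')}{W(z)}\,M_D(z).
\]
If $D\ne0$, then $M_D(z)>0$ for all $z\in\cK$.
\end{lemma}

\begin{proof}
A polynomial $E$ of total degree at most~$j$ is determined by its values on $z+[0,j]^2$.
By the equivalence of norms on such polynomials, $|E(u)|\le K(1+|u-z|)^j\max_{z+[0,j]^2}|E|$ for all~$u$.
By \eqref{e:ratio}, $W$ varies by a bounded factor on each of the squares $z+[0,j]^2$ and $z'+[0,j]^2$.
\end{proof}

In particular, there is $K_1\ge1$ such that $M_D(z')\le K_1M_D(z)$ whenever $|z'-z|\le4$ and the rectangle spanned by $z$ and~$z'$ lies in~$\cK$.

\subsection{Arrays that are almost integral on a square}
The following proposition is the arithmetic part of the proof.
It says that $G_D$ can be close to integers on a large square only if a nearby array of the same kind is integral.

\begin{proposition}\label{p:square}
There is $\eta_0>0$, depending only on~$j$, such that the following holds for all $n$ that are sufficiently large in terms of $j$ and~$p$.
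Let $m=\lfloor n^{1/4}\rfloor$, let $|y|\le2n$, and put $Q_k=y+[-km,km]^2$.
Suppose that $Q_{10}\subset\cK$ and that $\|G_D\|\le\eta\le\eta_0$ on~$Q_{10}$.
Then there is a polynomial $D_0$ such that, on~$Q_2$, the array $G_{D_0}$ is integer-valued and $|G_{D-D_0}|\le\eta$.
\end{proposition}

\begin{proof}
Assume that $\eta_0<1/3$, and let $N(z)$ be the integer nearest to~$G_D(z)$.
Then $N$ is a Pascal array on~$Q_{10}$, hence an integer-valued linear form on~$V_{Q_{10}}$.
By \eqref{e:der}, the formula
\[
R(e)=N(e^{(j+1)})
\]
defines an integer-valued linear form on~$V_{Q_9}$.
By \eqref{e:ode}, we have $R(z)=(N-G_D)(e_z^{(j+1)})$, thus $|R(z)|\le Kn^{j+1}$ on~$Q_9$.
Let $J=8j+12$.

\begin{claim}\label{c:ext}
The restriction of $R$ to $V_{Q_8}$ extends to a linear form $\tilde R:\,\cR\to\Z$ that vanishes on $\Phi^J\cR$ and satisfies $|\tilde R(t^i)|\le n^K$ for $0\le i<2J$.
\end{claim}

By Lemma~\ref{l:fourier} with $r=m$, we have $|\Delta^JR|\le Kn^{j+1}m^{-4j-5}<1$ on~$Q_8$.
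As $\Delta^JR$ is integer-valued, it vanishes on~$Q_8$.
By Lemma~\ref{l:forms}, the group $V_{Q_8}\cap\Phi^J\cR$ is generated by the elements $\Phi^Je_z$ with $z$ and $z-(J,J)$ in~$Q_8$.
So $R$ vanishes on this group.
Since $t(1-t)=1-\Phi$, both $t$ and $1-t$ are units modulo~$\Phi^J$.
Hence $\cR/\Phi^J\cR=\Z[t]/(\Phi^J)$, and $V_{Q_8}$ maps onto this quotient.
This gives~$\tilde R$.

Both $t^6-1$ and $(1-t)^6-1$ are divisible by~$\Phi$, hence nilpotent modulo~$\Phi^J$.
The binomial theorem therefore yields the following.
\begin{equation}\label{e:height}
\parbox{0.85\textwidth}{For $z\in Q_{10}$, the elements $e_z$ and $e_z^{-1}$ are congruent modulo $\Phi^J$ to integer polynomials of degree less than $2J$ whose coefficients are bounded by~$n^K$.}
\end{equation}
Writing $t^i=e_y\cdot(t^ie_y^{-1})$, we express $\tilde R(t^i)$ as a combination of the values $R(y-(r,0))$, $0\le r<2J$, with coefficients bounded by~$n^K$.
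This proves Claim~\ref{c:ext}.

\begin{claim}\label{c:prim}
There are an integer $\kappa\ge1$, depending only on~$j$, and a linear form $P:\,\cR\to\kappa^{-1}\Z$ such that $\tilde R(e)=P(e^{(j+1)})$ for all $e\in\cR$, and $|P(z)|\le n^K$ on~$Q_{10}$.
\end{claim}

Let $\cO=\Z[1/3][t]/(\Phi^J)$, and extend $\tilde R$ to~$\cO$ by linearity.
As $(\Phi')^2=4\Phi-3$ is a unit in~$\cO$, Newton's method gives $\tau\in\cO$ with $\Phi(\tau)=0$ and $\tau\equiv t$ modulo~$\Phi$.
Then $\tau^6=1$ and $1-\tau=\tau^{-1}$.

Let $\ell$ be a prime with $J<\ell\le m$.
Since $(t-\tau)^\ell=0$, we have $t^\ell\equiv\tau^\ell$ and $(1-t)^\ell\equiv\tau^{-\ell}$ modulo~$\ell\cO$.
For $0\le i\le j$ and $A,B\in\Z$, consider the point $z=(\ell A-1-i,\,\ell B-1)$.
It satisfies
\[
e_z=t^{i-\ell A}(1-t)^{-\ell B}\equiv t^i\,\tau^{\ell(B-A)}\pmod{\ell\cO}.
\]
All the coefficients of $e_z^{(j+1)}$ in \eqref{e:der} are divisible by~$\ell$.
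Indeed, those with $r\le j$ contain the factor~$\ell B$, and the last one contains the factor~$\ell A$.
Hence $\ell$ divides $R(z)$ if $z\in Q_8$.
As $\ell\le m$, we can choose $z\in Q_8$ with $B-A$ in any given class modulo~$6$.
It follows that
\[
\tilde R(t^i\tau^s)\in\ell\,\Z[1/3]\qquad(0\le i\le j,\ s\in\{0,1\}).
\]
By Claim~\ref{c:ext}, these rational numbers are bounded by~$n^K$, and their denominators divide a power of~$3$ that depends only on~$j$.
By Chebyshev's estimate, the product of the primes in $(J,m]$ is at least~$e^{cm}$.
So all these numbers are zero when $n$ is large.

The algebra $\mathbb{C}[t]/(\Phi^J)$ is the product of the two algebras $\mathbb{C}[t]/((t-\zeta_\pm)^J)$, and $\tau$ has the components~$\zeta_\pm$.
The two idempotents are thus linear combinations of $1$ and~$\tau$.
We have therefore shown that $\tilde R$ vanishes on the polynomials of degree at most~$j$ in each factor.
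This means that
\[
\tilde R(e)=\sum_\pm\sum_{r=j+1}^{J-1}c_r^\pm\,e^{(r)}(\zeta_\pm)
\]
for some complex numbers~$c_r^\pm$.
Hence $\tilde R(e)=P(e^{(j+1)})$ for a complex linear form~$P$ that vanishes on $\Phi^{J-j-1}\cR$.
The map $P\mapsto\tilde R$ is an injective linear map from the dual of $\cR/\Phi^{J-j-1}\cR$ to the dual of $\cR/\Phi^J\cR$.
It is defined over~$\Z$ and depends only on~$j$.
Since $\tilde R$ is integer-valued, $P$ takes values in $\kappa^{-1}\Z$ for some $\kappa=\kappa(j)$.
The bound on~$P$ follows from the bound on~$\tilde R$ and \eqref{e:height}, and Claim~\ref{c:prim} is proved.

\begin{claim}\label{c:sol}
There is a polynomial $D_0$ with $N-P=G_{D_0}$ on~$Q_7$.
\end{claim}

Let $V=V_{Q_8}\otimes\R$.
Let $V'$ be the space obtained from~$V$ by raising by $j+1$ both the admissible orders of the poles at $0$ and~$1$ and the required order of vanishing at infinity.
Then $V_{Q_7}\subset V'\subset V_{Q_9}\otimes\R$ and $\dim V'=\dim V+j+1$.
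The map $e\mapsto e^{(j+1)}$ sends $V$ injectively into~$V'$, so its image has codimension $j+1$.
The form $N-P$ vanishes on this image by Claim~\ref{c:prim}, and so do the forms $G_{D_0}$ with $\deg D_0\le j$ by \eqref{e:ode}.
By Lemma~\ref{l:growth}, $G_{D_0}$ is non-zero on~$V'$ if $D_0\ne0$.
Hence these forms make up the whole annihilator of the image, which proves Claim~\ref{c:sol}.

\smallskip
On~$Q_7$, we now have
\begin{equation}\label{e:rest}
G_{D-D_0}=(G_D-N)+P,
\end{equation}
thus $|G_{D-D_0}|\le n^K$ there.
For $z\in Q_2$, we compare $z$ with $z+(4m,4m)$ by means of Lemma~\ref{l:growth} and \eqref{e:ratio}.
This gives $|G_{D-D_0}(z)|\le n^K\lambda^{-8m}$.
Take $\eta_0=1/(4\kappa)$.
For large~$n$, \eqref{e:rest} shows that $|P|<1/\kappa$ on~$Q_2$, so $P=0$ on~$Q_2$.
Therefore $G_{D_0}=N$ and $G_{D-D_0}=G_D-N$ on~$Q_2$.
\end{proof}

\subsection{Sets that a random path avoids}
We place a square ahead of the path, at a distance where the fluctuations of the walk are comparable to its side.
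Let
\[
s_n=\lfloor\sqrt n\rfloor,\qquad m_n=\lfloor n^{1/4}\rfloor,\qquad Y_n=Z_n+(\lfloor ps_n\rfloor,\lfloor qs_n\rfloor),\qquad S_n=Y_n+[-10m_n,10m_n]^2.
\]
Note that $Y_{n+1}-Y_n\in\{0,1,2\}^2$, and that $Y_n/n\to(p,q)$ almost surely.
An \emph{antichain} is a set of pairwise incomparable points.

\begin{lemma}\label{l:avoid}
Let $\mathcal{D}\subset\N^2$ be a set that $(Z_n)$ almost surely visits only finitely often.
Then the following assertions hold almost surely.
\begin{enumerate}
\item The largest size of a subset of $\mathcal{D}\cap S_n$ that lies in a row, lies in a column, or is an antichain, is $o(m_n)$.
\item We have $\mathcal{D}\cap S_n=\emptyset$ for infinitely many~$n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $u\in S_n$ satisfies $u-Z_n=s_n(p,q)+O(\sqrt{s_n})$.
By the local limit theorem of de Moivre and Laplace, the conditional probability of visiting~$u$, given $x_{[0,n)}$, is at least $c/m_n$ for large~$n$.

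Let $h_n$ be the conditional probability of visiting $\mathcal{D}$ at some time $\ge n$, given $x_{[0,n)}$.
By L\'evy's zero-one law, $h_n\to0$ almost surely.
Visits to distinct points of an antichain are disjoint events.
For distinct points~$u$ of a column, the events that the path visits~$u$ and then takes the step $(1,0)$ are disjoint, and similarly for rows.
So a set as in~(1) has at most $Km_nh_n$ elements.

For~(2), define $n_{k+1}=n_k+2s_{n_k}$, starting from a large integer.
The points of $S_{n_k}$ have levels in $(n_k,n_{k+1}]$.
If $S_{n_k}$ meets~$\mathcal{D}$, then the conditional probability of visiting $\mathcal{D}$ during this time interval is at least $c/m_{n_k}$.
As $n_k$ is of order~$k^2$, the series $\sum_k1/m_{n_k}$ diverges.
By the conditional Borel-Cantelli lemma, almost surely $S_{n_k}$ misses $\mathcal{D}$ for infinitely many~$k$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:dio}}
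Let
\[
L=5(j+1),\qquad \eta=\min\big(\eta_0,\ 2^{-2L-2},\ 1/(4K_1)\big).
\]
Call $z$ a \emph{defect} if $\|G_D(z)\|>\eta$.
The event that $(Z_n)$ visits infinitely many defects is invariant under finite permutations of the coordinates, so it has probability $0$ or~$1$.
We suppose that it has probability~$0$, and we show that $D\in\Z[t]$.

Fix a path with $Y_n/n\to(p,q)$ for which Lemma~\ref{l:avoid} holds for the set of defects.
Choose $n_0$ such that $S_{n_0}$ contains no defect.
We take $n_0$ so large that $S_n\subset\cK$ and the estimates below hold for all $n\ge n_0$.
This is a condition on $j$, $p$ and the path only.
Let $D_0$ be given by Proposition~\ref{p:square} for $y=Y_{n_0}$, and write $M=M_{D-D_0}$.

Let $z_0=Y_{n_0}-(2m_{n_0},2m_{n_0})$, and let $\Pi_n$ be the rectangle with corners $z_0$ and~$Y_n$.
It contains $Y_n-[0,m_n]^2$ for all $n\ge n_0$.
Indeed, $m_n\le2m_{n_0}$ for $n\le2n_0$, and both sides of $\Pi_n$ are at least $cn$ for $n\ge2n_0$.
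Fix $\rho>0$ with $(\Theta\lambda)^\rho\le\lambda^{1/4}$, so that $\rho<1/8$, and put
\[
r_n=\lfloor\rho\,m_n\rfloor,\qquad U_n=Y_n-(r_n,r_n).
\]
We prove by induction that, for all $n\ge n_0$,
\begin{equation}\label{e:ind}
G_{D_0}\text{ is integer-valued on }\Pi_n,\qquad\text{and}\qquad M(U_n)\le\eta.
\end{equation}
For $n=n_0$, this follows from Proposition~\ref{p:square}.
Assume \eqref{e:ind} for~$n$.

\begin{claim}\label{c:int}
The array $G_{D_0}$ is integer-valued on~$\Pi_{n+1}$.
\end{claim}

We pass from $\Pi_n$ to $\Pi_{n+1}$ by adding at most two columns and two rows, one at a time.
Suppose that we add the column $a=a_*$ to a rectangle on which $G_{D_0}$ is integer-valued; the case of a row is symmetric.
By Pascal's rule, $G_{D_0}$ is constant modulo one on the new column.
Let $\delta\in[-1/2,1/2]$ represent this constant, and suppose that $\delta\ne0$.

Apply \eqref{e:ode} and \eqref{e:der} at a point $(a_*-j-1,b)$, with $b$ chosen so that all the terms but the last lie in the old rectangle.
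This gives $a_*^{\underline{j+1}}\,\delta\in\Z$, thus $|\delta|\ge(2n)^{-j-1}$.
Let $h$ be the least positive integer with $h^L|\delta|\ge2^{-L-1}$.
Then
\[
2^{-L-1}\le h^L|\delta|\le1/2\qquad\text{and}\qquad h\le(2n)^{1/5}+1=o(m_n).
\]

Let $b_n$ be the second coordinate of~$Y_n$, and consider the segment
\[
I=\{(a_*+L,b):\ b_n-m_n\le b\le b_n-m_n/2\}\subset S_n.
\]
By Pascal's rule, the $L$-th backward difference of $b\mapsto G_{D_0}(a_*+L,b)$ is $G_{D_0}(a_*,b)$, which is congruent to~$\delta$ in this range.
Passing to differences with step~$h$, we get
\[
\sum_{i=0}^L(-1)^i\binom Li\,G_{D_0}(a_*+L,\,b-ih)\equiv h^L\delta\pmod1
\]
whenever the $L+1$ points lie in~$I$.
One of these points therefore satisfies $\|G_{D_0}\|\ge2^{-2L-1}$.
There are at least $m_n/4$ admissible values of~$b$, so $I$ contains at least $m_n/(4L+4)$ such points.

On the other hand, \eqref{e:ratio} gives $W(z)/W(U_n)\le\Theta^{r_n+L+2}\lambda^{r_n-m_n/2}\le K\lambda^{-m_n/4}$ for $z\in I$.
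By Lemma~\ref{l:growth} and \eqref{e:ind}, we have $|G_{D-D_0}|<2^{-2L-2}$ on~$I$.
Hence the points found above are defects.
This contradicts Lemma~\ref{l:avoid}~(1), and Claim~\ref{c:int} is proved.

\begin{claim}\label{c:small}
We have $M(U_{n+1})\le\eta$.
\end{claim}

Write $U=U_{n+1}$ and $r=r_{n+1}$, and suppose that $M(U)>\eta$.
As $|U-U_n|\le4$, we have $M(U)\le K_1\eta$.
For $|k|\le\rho r$, Lemma~\ref{l:growth} and \eqref{e:ratio} give
\[
M\big(U+(-\lfloor r/2\rfloor,k)\big)\le Kr^j\lambda^{-r/4}M(U),\qquad
M(U)\le Kr^j\lambda^{-r/4}M\big(U+(\lfloor r/2\rfloor,k)\big).
\]
So $M$ is at most~$\eta$ at the left end of the row segment $U+[-\lfloor r/2\rfloor,\lfloor r/2\rfloor]\times\{k\}$, and it exceeds~$\eta$ at the right end.
The first point $z_k$ of this segment at which $M$ exceeds~$\eta$ satisfies
\[
\eta<M(z_k)\le K_1\eta\le1/4.
\]
The square $z_k+[0,j]^2$ lies in~$\Pi_{n+1}$, where $G_D\equiv G_{D-D_0}$ modulo one by Claim~\ref{c:int}.
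Therefore this square contains a defect~$u_k$.

If $u_k\le u_{k'}$, then $z_k\le z_{k'}+(j,j)$, thus $W(z_k)/W(z_{k'})\le K\lambda^{-|z_k-z_{k'}|}$.
As $M(z_k)/M(z_{k'})>1/K_1$, Lemma~\ref{l:growth} shows that $|z_k-z_{k'}|$ is bounded by an integer~$K_2$.
Hence the points $u_k$ with $k$ divisible by $K_2+1$ are distinct and form an antichain.
They are at least $c\,m_{n+1}$ defects in~$S_{n+1}$, which contradicts Lemma~\ref{l:avoid}~(1).
This proves Claim~\ref{c:small}, and with it \eqref{e:ind}.

\smallskip
By Stirling's formula, $W(U_n)$ grows exponentially.
Lemma~\ref{l:growth} and \eqref{e:ind} give
\[
M(U_{n_0})\le K\,n^j\,\frac{W(U_{n_0})}{W(U_n)}\,\eta\to0,
\]
so $D=D_0$.
Hence $G_D$ is integer-valued on $\bigcup_n\Pi_n=z_0+\N^2$.
By repeated use of $G_D(a-1,b)=G_D(a,b)-G_D(a,b-1)$, it is integer-valued at all points $(a,b)$ with $a\ge0$ and $b=|z_0|$.
For this~$b$, we have
\[
\sum_{a\ge0}G_D(a,b)\,t^a=D(t)\,(1-t)^{-b-1},
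\]
and therefore $D\in\Z[t]$.
This concludes the proof of Theorem~\ref{t:dio}.

\section{Coboundaries and weak mixing}\label{sec:cob}

\subsection{Statement of the results}
A function $\varphi:\,X\to\T$ is a \emph{measurable coboundary} for $(T_\omega,\mu_p)$ if $\varphi=\psi\circ T_\omega-\psi$ holds $\mu_p$-almost everywhere for some measurable $\psi:\,X\to\T$.

\begin{theorem}\label{t:cob}
Let $\omega$ be any order on the Pascal diagram, let $0<p<1$, and let $\varphi:\,X\to\T$ be $j$-local.
Then $\varphi$ is a measurable coboundary for $(T_\omega,\mu_p)$ if and only if $\varphi[v]=0$ for all $v\in\A_j$.
In this case, every transfer function~$\psi$ agrees almost everywhere with a $j$-local function.
\end{theorem}

\begin{theorem}\label{t:wm}
For every order~$\omega$ on the Pascal diagram and every $0<p<1$, the system $(X,T_\omega,\mu_p)$ is weakly mixing.
In particular, the Pascal adic transformation is weakly mixing for each of its non-atomic ergodic invariant probability measures.
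\end{theorem}

Theorem~\ref{t:wm} is the case $j=0$ of Theorem~\ref{t:cob}.
Indeed, by ergodicity, an eigenfunction for $e^{2\pi i\alpha}$ has constant modulus, so the constant function~$\alpha$ is a measurable coboundary.
Its sum over the only tower of level~$0$ is~$\alpha$.
Hence $\alpha=0$ in~$\T$, and the eigenfunction is constant.

\subsection{Eliminating the order}
A transfer function assigns approximate values $\theta^-(z)$ and $\theta^+(z)$ to the two ends of the tower of~$z$, and these values must match when towers are stacked.
The matching conditions depend on the order.
The following lemma extracts from them a relation that does not.

\begin{lemma}\label{l:order}
There are an integer $r\ge6$ and a constant $B$ such that the following holds for every order~$\omega$ and every square $Q=y+[-r,r]^2\subset\N^2$.
Let $\theta^-,\theta^+:\,Q\to\T$ and $\varepsilon\ge0$.
Suppose that, for each $w\in Q$ having two parents in~$Q$,
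\begin{equation}\label{e:match}
\|\theta^-(w)-\theta^-(w')\|\le\varepsilon,\qquad\|\theta^+(w')-\theta^-(w'')\|\le\varepsilon,\qquad\|\theta^+(w'')-\theta^+(w)\|\le\varepsilon.
\end{equation}
Then $\|\Delta^3(\theta^+-\theta^-)(y)\|\le B\varepsilon$.
\end{lemma}

\begin{proof}
Choose $r\ge6$ with $B_3\,r^{-1/2}<1$.
Form a graph on $Q\times\{-,+\}$ by joining the three pairs that are compared in \eqref{e:match}, for each~$w$.
The expression $\Delta^3(\theta^+-\theta^-)(y)$ is an integer linear combination of the values of~$\theta$ at the vertices of this graph, and the absolute values of its coefficients add up to~$16$.

We claim that the coefficients add up to zero on each connected component.
Let $\vartheta$ be the integer-valued indicator function of a component, and let $F=\vartheta^+-\vartheta^-$.
The three differences in \eqref{e:match} vanish for~$\vartheta$, hence $F(w)=F(w')+F(w'')$.
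So $F$ is a Pascal array with values in $\{0,\pm1\}$.
By Lemma~\ref{l:fourier}, the integer $\Delta^3F(y)$ has absolute value less than~$1$, and this is the claim.

The values of $\theta$ on a component are within $2|Q|\varepsilon$ of each other.
The lemma follows with $B=32\,(2r+1)^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:cob}}
For a path $\gamma$ of length at least~$j$, let $S(\gamma)$ be the sum of~$\varphi$ over the paths that precede $\gamma$ in its tower.

Suppose first that $\varphi[v]=0$ for all $v\in\A_j$, and put $\psi(x)=S(x_{[0,j)})$.
If $x_{[0,j)}$ is not last in its tower, then $\psi(T_\omega x)-\psi(x)=\varphi(x)$ by definition.
If it is last, then $\psi(x)=-\varphi(x)$, and $T_\omega x$ begins with the first path of a tower of level~$j$, so that $\psi(T_\omega x)=0$.
Thus $\varphi$ is a coboundary.
By ergodicity, any other transfer function differs from~$\psi$ by a constant.

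Conversely, suppose that $\varphi=\psi\circ T_\omega-\psi$ with $\psi$ measurable.
Let $f=e^{2\pi i\psi}$, and let $f_n$ be the conditional expectation of~$f$ given $x_{[0,n)}$.
Let $\gamma$ be a path to a vertex~$z$ of level $n\ge j$, and let $\gamma_0$ be the first path in the tower of~$z$.
Then $\psi(\gamma x)=\psi(\gamma_0x)+S(\gamma)$ for almost every~$x$.
Hence
\[
f_n(\gamma)=c(z)\,e^{2\pi iS(\gamma)},\qquad\text{where } c(z)=f_n(\gamma_0).
\]

When a path to a parent~$v$ of~$w$ is extended by the edge to~$w$, the sum~$S$ increases by an amount $o(v,w)$.
This amount is $\varphi[w']$ if $v=w''$, and it is~$0$ otherwise.
Therefore
\[
|f_{n+1}-f_n|=d(Z_n,Z_{n+1}),\qquad\text{where } d(v,w)=\big|c(w)\,e^{2\pi i\,o(v,w)}-c(v)\big|.
\]
Since martingale increments are orthogonal, we have $\sum_{n\ge j}\int d(Z_n,Z_{n+1})^2\,d\mu_p\le1$.

Let $r$ be as in Lemma~\ref{l:order}, and let $d_n$ be the maximum of $d(v,w)$ over the edges in the square $Z_n+[0,2r]^2$.
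Given $x_{[0,n)}$, each of these edges is used during the next $4r$ steps with probability at least $\min(p,q)^{4r}$.
It follows that $\sum_n\int d_n^2\,d\mu_p<\infty$, thus $d_n\to0$ almost surely.
Moreover, $|c(Z_n)|=|f_n|\to1$ almost surely by the martingale convergence theorem.
Hence $|c|\to1$ uniformly on $Z_n+[0,2r]^2$.
On this square, set
\[
\theta^-(z)=\frac{1}{2\pi}\arg c(z),\qquad\theta^+(z)=\theta^-(z)+\varphi[z].
\]
Up to errors that tend to zero, we have $\theta^-(w')=\theta^-(w)$ and $\theta^-(w'')=\theta^-(w)+\varphi[w']$.
As $\varphi[w]=\varphi[w']+\varphi[w'']$, the conditions \eqref{e:match} hold with $\varepsilon\to0$.

Choose real numbers $\beta_v$ that represent $\varphi[v]$, $v\in\A_j$, and let $D=\sum_v\beta_v\,t^{v_1}(1-t)^{v_2}$.
By \eqref{e:sums} and \eqref{e:GD}, we have $\varphi[z]=G_D(z)$ modulo one.
Since $\Delta^3G_D=G_{\Phi^3D}$, Lemma~\ref{l:order} shows that
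\[
\big\|G_{\Phi^3D}\big(Z_n+(r,r)\big)\big\|\to0\qquad\text{almost surely.}
\]
Conditionally on $Z_{2r}=(r,r)$, the process $(Z_{n+2r})$ has the same law as $(Z_n+(r,r))$.
Hence $\|G_{\Phi^3D}(Z_n)\|\to0$ with positive probability.
By Theorem~\ref{t:dio}, applied with $j+6$ in place of~$j$, we have $\Phi^3D\in\Z[t]$.
As $\Phi$ is monic, this gives $D\in\Z[t]$.
Thus all $\beta_v$ are integers, and Theorem~\ref{t:cob} is proved.

\section{Consequences}\label{sec:cons}

\subsection{$S$-adic shifts}
Let $\boldsymbol{\sigma}=(\sigma_n)_{n\ge1}$ be the sequence of morphisms defined by an order~$\omega$, and identify $\A_1$ with $\{0,1\}$.
Its $S$-adic shift $X_{\boldsymbol{\sigma}}$ consists of the points of $\{0,1\}^\Z$ all of whose subwords occur in some word $\sigma_1\circ\cdots\circ\sigma_{n-1}(z)$, $z\in\A_n$.
This word lists the first edges of the paths in the tower of~$z$.
Hence $\pi(x)=((T_\omega^kx)_0)_{k\in\Z}$ defines a measurable factor map from $(X,T_\omega,\mu_p)$ into~$X_{\boldsymbol{\sigma}}$.
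For the classical order, it is an isomorphism onto its image by \cite{MP}.
As weak mixing passes to factors, we obtain the following.

\begin{corollary}
For every sequence of morphisms~$\boldsymbol{\sigma}$ with the Pascal incidence matrices and every $0<p<1$, the shift $X_{\boldsymbol{\sigma}}$ is weakly mixing for the measure~$\pi_*\mu_p$.
\end{corollary}

\subsection{Flows, induced maps and extensions}
Theorem~\ref{t:cob} also determines the eigenvalues of systems that are built from $T_\omega$ with local data.

\begin{corollary}\label{c:flows}
Let $\omega$ be any order, let $0<p<1$, and let $\alpha\in\R$.
\begin{enumerate}
\item
Let $h:\,X\to(0,\infty)$ be $j$-local.
Then $\alpha$ is an eigenfrequency of the special flow over $(T_\omega,\mu_p)$ with roof~$h$ if and only if $\alpha\,h[v]\in\Z$ for all $v\in\A_j$.
In particular, if the edges $0$ and~$1$ are given lengths $\ell_0$ and~$\ell_1$, then the flow is weakly mixing if and only if $\ell_0/\ell_1$ is irrational.
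\item
Let $A$ be a non-empty union of cylinders of length~$j$.
Then $e^{2\pi i\alpha}$ is an eigenvalue of the map induced by $T_\omega$ on~$A$ if and only if $\alpha\,1_A[v]\in\Z$ for all $v\in\A_j$.
\item
Let $\varphi$ be a $j$-local function with values in a compact metrizable abelian group~$\Gamma$.
The extension $(x,g)\mapsto(T_\omega x,\,g+\varphi(x))$ is ergodic for the product of $\mu_p$ and Haar measure if and only if the elements $\varphi[v]$, $v\in\A_j$, generate a dense subgroup of~$\Gamma$.
It is weakly mixing if and only if the elements $\varphi[v]-C(v)\,\varphi[(j,0)]$ do.
\end{enumerate}
\end{corollary}

\begin{proof}
The eigenvalue conditions in (1) and~(2) say that $\alpha h$, respectively $\alpha1_A$, is a measurable coboundary modulo one.
In~(3), the extension is ergodic if and only if $\chi\circ\varphi$ is not a measurable coboundary for any non-trivial character $\chi:\,\Gamma\to\T$.
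As the base is weakly mixing, the extension is weakly mixing if and only if $\chi\circ\varphi-\alpha$ is not a measurable coboundary for any such~$\chi$ and any~$\alpha$.
The tower sums of this function are $\chi(\varphi[v])-\alpha\,C(v)$, and $C(j,0)=1$.
Now apply Theorem~\ref{t:cob}.
\end{proof}

\subsection{Other diagrams}
Our arguments give no information on strong mixing or on the spectral type.
They also use the shape of the Pascal diagram in Claim~\ref{c:sol}, where the residue forms $G_{D_0}$ are the only solutions of \eqref{e:ode}.
For the diagrams of M\'ela \cite{Mela}, whose heights are the coefficients of $(1+t+\cdots+t^d)^n$, integrals between the roots of this polynomial give further solutions of the corresponding recurrence.

\begin{question}
Is every Vershik map on such a diagram, or on the multinomial diagram in dimension at least three, weakly mixing for each fully supported ergodic probability measure?
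\end{question}

\end{document}
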